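\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sS}{\mathscr{S}}

\title[Quaternionic cusp forms on $G_2$]{Automatic convergence and arithmeticity of quaternionic cusp forms on $G_2$, and their $p$-adic weights}
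\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the Fourier expansions of quaternionic cusp forms on the split group $G_2$, of any weight $k\ge1$ and any level, by linear relations with cyclotomic coefficients. No growth condition is needed. It follows that these forms have a basis with cyclotomic Fourier coefficients, which Pollack had proved for even $k\ge6$. It also follows that the Hecke eigenvalues of an eigenform generate a number field, even in the non-cohomological weight one. Finally, we prove for $G_2$ the theorems of Serre and Katz on congruences between forms of different weights.
\end{abstract}

\maketitle

\section{Introduction}

Given positive integers $\kappa$ and $N$, let $S_\kappa(\Gamma(N))$ be the space of elliptic cusp forms of weight $\kappa$ and level $N$, regarded as a subspace of $\C[[q^{1/N}]]$. Fix a prime $p$ and an isomorphism $\C\simeq\C_p$, and let $\cO\subset\C$ be the resulting valuation ring. The arithmetic theory of these forms starts from two properties of their expansions.

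\begin{fact}[cf.\ \cite{Sh,Se,Ka}]
{\it
\begin{enumerate}
\item[(I)] The space $S_\kappa(\Gamma(N))$ is stable under $\mathrm{Aut}(\C)$. Hence it has a basis with algebraic coefficients, and the Hecke eigenvalues of an eigenform generate a number field.
\item[(II)] Suppose that $p\nmid N$. If a finite sum $\sum_\kappa f_\kappa$ with $f_\kappa\in S_\kappa(\Gamma(N))$ has coefficients in $\cO$, then so does $\sum_\kappa u^\kappa f_\kappa$ for every $u\in\Z_p^\times$.
\end{enumerate}}
\end{fact}

Assertion (II) is the reason why a $p$-adic limit of modular forms has a weight. Both assertions reflect the algebraic geometry of modular curves.

The split group $G_2$ has no Shimura variety. Nevertheless, Gan, Gross and Savin \cite{GGS}, building on \cite{GW,Wa}, found a class of automorphic forms on it which have scalar Fourier coefficients, indexed by binary cubic forms. These are the \emph{quaternionic modular forms} of weight $k\ge1$. Pollack \cite{P1} made their Fourier expansion explicit, on $G_2$ and on the quaternionic groups of type $F_4$, $E_6$, $E_7$ and $E_8$. One may then ask whether Fact 1.1 holds for them.

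Two results in the direction of (I) are due to Pollack. In \cite{P2} he showed, by means of an exceptional theta lift, that the cusp forms on $G_2$ of \emph{even} weight $k\ge6$ have a basis with cyclotomic coefficients. In \cite{P3} he treated all weights on $F_4$ and $E_n$ by proving an \emph{automatic convergence} theorem: every formal Fourier series with the right symmetries is a cusp form. That proof uses a parabolic subgroup with orthogonal Levi factor. As he points out, $G_2$ has no such subgroup, and the argument does not specialize to it.

In this article we settle the remaining exceptional group $G_2$, in every weight $k\ge1$ and every level. We prove:
\begin{enumerate}
\item[(a)] a formal Fourier series is the expansion of a cusp form if and only if certain $q$-series formed from its coefficients are elliptic cusp forms, with prescribed transformation laws (Theorems 4.3 and 5.2);
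\item[(b)] the cusp forms are stable under $\mathrm{Aut}(\C)$ and have a basis with cyclotomic coefficients, and the Hecke eigenvalues of an eigenform generate a number field (Theorem 6.1);
\item[(c)] the analogue of Fact 1.1\,(II) holds, so that congruent forms have congruent weights (Theorem 6.2 and Corollary 6.3).
\end{enumerate}
In weight one the archimedean representation is a limit of discrete series. Its infinitesimal character is singular, so these forms do not occur in the Betti cohomology of $G_2$ with any coefficient system. For them, the last part of (b) is a case of the conjecture that algebraic automorphic representations are arithmetic (cf.\ \cite{BG}).

The proof has two new ingredients. First, if one sums the Fourier coefficients over cubics $-mx^3+bx+d$, grading by $b$, one obtains an elliptic cusp form of weight $3k+1$. Inserting the $j$-th Gegenbauer polynomial in $d$ gives weight $3k+1+3j$ (\S\S3--4). Each coefficient of these forms is a long sum over $d$. The second ingredient recovers the individual terms of that sum from its additive twists, by Dirichlet's approximation theorem. This bounds the coefficients of height $Y$ by those of height about $Y^{3/4}$ (\S5).

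The overall plan, a converse theorem followed by a quantitative Sturm bound and reduction theory, is that of \cite{P3}; see also \cite{BR,P4} for holomorphic forms. We also need a second family of $q$-series, of weight $k+1/2$. It is due to Pollack \cite{P3}, and we derive it together with the first one.

\begin{notation}
Put $e(x)=\exp(2\pi ix)$ and $q^b=e(b\tau)$. Let $\A=\R\times\A_f$ be the adele ring, and $\psi$ the character of $\A/\Q$ with $\psi_\infty=e$.

Let $G$ be the Chevalley group of type $G_2$ over $\Z$, with simple roots $\alpha$ (long) and $\beta$ (short). We choose a Chevalley basis with
\[
[X_\beta,X_\alpha]=X_{\alpha+\beta},\qquad [X_\beta,X_{\alpha+\beta}]=2X_{\alpha+2\beta},\qquad [X_\beta,X_{\alpha+2\beta}]=3X_{\alpha+3\beta}.
\]
For a root $\delta$, put $x_\delta(t)=\exp(tX_\delta)$. Let $\delta^\vee$ be the coroot, and $S_\delta\simeq\SL_2$ the subgroup generated by $x_{\pm\delta}$. Let $K_\infty\subset G(\R)$ be the fixed group of the Chevalley involution. Put $K_f=G(\widehat\Z)$, and let $K(N)\subset K_f$ be the principal congruence subgroup.

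Let $MR$ be the Heisenberg parabolic subgroup. Its Levi factor $M\simeq\mathrm{GL}_2$ contains $S_\beta$. The center of its unipotent radical $R$ is the root group of $\nu=2\alpha+3\beta$, and we regard $\nu$ as a character of $M$. We have $G(\A_f)=R(\A_f)M(\Q)K_f$. To $w=(w_0,w_1,w_2,w_3)$ we attach the cubic form $f_w=\sum_i w_ix^{3-i}y^i$, its discriminant $\Delta(w)$, and the character $\psi_w$ of $R$ with
\[
\psi_w(x_{\alpha+(3-i)\beta}(t))=\psi(w_it).
\]
For $\mu\in M$ define $w\cdot\mu$ by $\psi_{w\cdot\mu}(n)=\psi_w(\mu n\mu^{-1})$. Then $S_\beta$ acts by linear substitutions, and
\[
f_{w\cdot x_\beta(t)}(x,y)=f_w(x+ty,y),\qquad w\cdot\alpha^\vee(s)=(s^{-1}w_0,w_1,sw_2,s^2w_3),\qquad \nu(\alpha^\vee(s))=s.
\]
For coprime integers $c$ and $s>0$, a computation in $\SL_2$ gives
\begin{equation}\label{eq:iw}
x_\alpha(c/s)\in\alpha^\vee(1/s)\,x_{-\alpha}(\Q)\,S_\alpha(\Z),\qquad
x_{-\alpha}(c/s)\in x_\alpha(\Q)\,\alpha^\vee(s)\,S_\alpha(\Z).
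\end{equation}
\end{notation}

\section{Quaternionic cusp forms and their Fourier coefficients}

This section collects the known results that we use. Fix $k\ge1$, and let $K_\infty$ act on $V_k=\mathrm{Sym}^{2k}\C^2$ through its long root $\mathrm{SU}(2)$. A smooth function $G(\R)\to V_k$ is called \emph{quaternionic} if it is right $K_\infty$-equivariant and is killed by the Schmid operator. About this operator we only need to know that it is a linear differential operator commuting with left translations. Let $\sS_k(N)$ be the finite-dimensional space of cuspidal automorphic forms $G(\Q)\backslash G(\A)/K(N)\to V_k$ which are quaternionic in the real variable.

Let $\Omega$ be the cone of non-zero $w\in\R^4$ such that all roots of $f_w$ are real.

\begin{fact}[\cite{Wa,P1}; cf.\ \S3 of \cite{P3}]
{\it
\begin{enumerate}
\item[(I)] For $w\in\Omega$, the quaternionic functions of moderate growth which transform by $\psi_w$ under $R(\R)$ on the left form a line. It is spanned by the function $W_w$ with
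\[
W_w(\mu)=\nu(\mu)^k|\nu(\mu)|\sum_{v=-k}^k\Bigl(\frac{|z|}{z}\Bigr)^{v}K_v(|z|)\,\mathbf e_v,\qquad z=z(w\cdot\mu),\quad \mu\in M(\R).
\]
Here $\{\mathbf e_v\}$ is a basis of $V_k$, and $z$ is a fixed complex linear form without zeros on $\Omega$.
\item[(II)] The $\psi_w$-Fourier coefficient of $\varphi\in\sS_k(N)$ has the form $\varphi_w(g)=a_w(g_f)W_w(g_\infty)$, and it vanishes unless $\Delta(w)>0$. If $B_\alpha\subset S_\alpha$ is the upper triangular subgroup, then
\begin{equation}\label{eq:rec}
\varphi(g)=\sum_{w_0=0}\varphi_w(g)+\sum_{\gamma\in B_\alpha(\Q)\backslash S_\alpha(\Q)}\ \sum_{w_0\ne0}\varphi_w(\gamma g).
\end{equation}
\end{enumerate}}
\end{fact}

By (I) we have $W_w(\mu g)=\nu(\mu)^k|\nu(\mu)|W_{w\cdot\mu}(g)$. Since $|z(w)|\gg\|w\|$ on $\Omega$, every right derivative $D$ satisfies
\begin{equation}\label{eq:decay}
DW_w(n\mu\varrho)\ll|\nu(\mu)|^{k+1}\|w\cdot\mu\|^{-A}\qquad(n\in R(\R),\ \varrho\in K_\infty)
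\end{equation}
for all large $A$. Likewise, if $\|w\|$ is bounded below, all derivatives of $W_w(g)$ in $g$ and in $w$ have moderate growth in $g$, uniformly in $w$.

By a \emph{system} of weight $k$ and level $N$ we mean a family of functions $a_w:G(\A_f)/K(N)\to\C$, indexed by $w\in\Q^4$ and vanishing unless $\Delta(w)>0$, such that
\begin{equation}\label{eq:sys}
a_w(ng)=\psi_w(n)a_w(g),\qquad a_{w\cdot\gamma}(g)=\nu(\gamma)^k|\nu(\gamma)|\,a_w(\gamma g)
\end{equation}
for $n\in R(\A_f)$ and $\gamma\in M(\Q)$. A system is determined by its values at $g\in K_f$, and these vanish unless $w\in N^{-1}\Z^4$. We say that it has \emph{polynomial growth} if these values are $O(\|w\|^C)$ for some $C$. The coefficients of $\varphi\in\sS_k(N)$ form a system. It has polynomial growth, since $\varphi$ is bounded and $\{\Delta>0\}$ is a single $M(\R)$-orbit.

We measure $w$ by the \emph{height} $H(w)=w_1^2-3w_0w_2$, which is invariant under $x_\beta(t)$ and $\alpha^\vee(s)$.

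\begin{lem}
Suppose that $\Delta(w)>0$.
\begin{enumerate}
\item[(I)] We have $H>0$ and $27w_0^2\Delta\le4H^3$. If $w_0\ne0$, $w_1$ and $w_2$ are fixed, then $w_3$ ranges over an interval of length $4H^{3/2}/(27w_0^2)$.
\item[(II)] If $w$ has minimal height in its $S_\beta(\Z)$-orbit, then $H\le\Delta^{1/2}$ and $w_0^2\le H$.
\item[(III)] There are finitely many $S_\beta(\Z)$-orbits of such $w\in N^{-1}\Z^4$ with bounded $\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
The height is the leading coefficient of the Hessian of $f_w$, a positive definite quadratic form of discriminant $-3\Delta$. Moreover,
\[
4H^3=(2w_1^3-9w_0w_1w_2+27w_0^2w_3)^2+27w_0^2\Delta .
\]
This identity and Gauss's reduction theory give (I) and (II). Assertion (III) is the classical finiteness of class numbers of binary cubic forms.
\end{proof}

\section{Archimedean Fourier--Jacobi integrals}

Here we compute the local integrals which turn the functions $W_w$ into exponentials. Fix a rational number $m>0$. We treat two cases at once:
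\[
\begin{array}{c|c|c}
 & \text{Case I} & \text{Case II}\\ \hline
\delta & \alpha+\beta & \alpha\\
\text{roots of }U & -\alpha,\ \beta,\ \alpha+2\beta,\ \alpha+3\beta,\ \nu & \beta,\ \alpha+\beta,\ \alpha+2\beta,\ \alpha+3\beta,\ \nu\\
X & \{x_{-\alpha}(u)x_\beta(t)\} & \{x_\beta(t)\}\\
w(b,d) & (-m,0,b,d) & (0,-m,0,b)\\
\Delta(w(b,d)) & 4mb^3-27m^2d^2 & 4m^3b\\
\kappa & 3k+1 & k+1/2
\end{array}
\]
In Case II the variable $d$ is absent, all terms involving it are to be omitted, and the index $j$ below is $0$.

In Case I the group $U$ is a conjugate of $R$. In Case II it becomes a Heisenberg group modulo its last two root groups. In both cases $S=S_\delta$ normalizes $U$, the group $X$ is abelian, and $U=U_0X$ with $U_0=U\cap R$. The characters $\psi_{w(b,d)}$ have a common restriction $\chi$ to $U_0$.

Let $\omega$ be the representation of $U(\A)$ induced from $\chi^{-1}$, realized on the Schwartz space $\mathcal S(X(\A))$. It extends to the Weil representation of $U(\A)\rtimes\widetilde S(\A)$, and we have the theta functions $\theta_\Phi(g)=\sum_{x\in X(\Q)}(\omega(g)\Phi)(x)$ (cf.\ \cite{Ik}). In Case II, $\widetilde S$ is the metaplectic cover. In Case I the cover splits, because $\mathrm{Sym}^3:\SL_2\to\mathrm{Sp}_4$ has even Dynkin index $10$, and we take $\widetilde S=S$.

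Let $\mathcal V$ be the span of the functionals $\Psi\mapsto\lambda(D\Psi(g))$ on smooth $K_\infty$-equivariant functions, where $\lambda\in V_k^*$, $g\in G(\R)$, and $D$ is a right derivative. The group $G(\R)$ acts on $\mathcal V$, and we write $\Psi(gv)=v(\Psi(g\,\cdot))$. Let $\Xi$ be the tensor product of the spaces of $\SO(2)$-finite vectors in $\mathcal V$ and in $\mathcal S(X(\R))$, where $\SO(2)\subset S(\R)\cap K_\infty$ is replaced by its cover when necessary. Regarding $\xi\in\mathcal V\otimes\mathcal S(X(\R))$ as a $\mathcal V$-valued function, put
\[
\langle\Psi,\xi\rangle=\int_{X(\R)}\Psi(x\,\xi(x))\,dx,\qquad I_\xi(b,d)=\langle W_{w(b,d)},\xi\rangle\quad(w(b,d)\in\Omega).
\]

Let $t(y)=\delta^\vee(y^{1/2})$. Its determinant on $X$ is $y^{-2}$ in Case I and $y^{-1/2}$ in Case II, while $\nu(t(y))$ is $y^{3/2}$ and $y^{1/2}$, respectively. Write the integral as one over $U_0\backslash U$ and conjugate the variable. This gives
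\begin{equation}\label{eq:borel}
I_{x_\delta(x)t(y)\xi}(b,d)=e(bx)\,y^{\kappa/2}\,I_\xi(yb,y^{3/2}d).
\end{equation}
Put $E=X_\delta$, $F=X_{-\delta}$, and
\[
\cE=2b\partial_b+3d\partial_d,\qquad \cL=b\,\partial_b^2+3d\,\partial_b\partial_d+\frac{b^2}{3m}\,\partial_d^2+\kappa\,\partial_b .
\]

\begin{prop}
\begin{enumerate}
\item[(I)] For $\xi\in\Xi$ we have $I_{E\xi}=2\pi ib\,I_\xi$ and $I_{F\xi}=-(2\pi i)^{-1}\cL I_\xi$.
\item[(II)] The image of $\Xi$ under $\xi\mapsto I_\xi$ is $\mathcal P=\C[b,d]\exp(-2\pi b)$.
\end{enumerate}
\end{prop}

\begin{proof}
The first formula in (I) follows from \eqref{eq:borel}. For the second, we begin by expressing the action of $F$ as a left derivative.

Put $(\Psi\cdot Y)(g)=\frac{d}{ds}\Psi(\exp(sY)g)|_{s=0}$; this is a right action of the enveloping algebra. Write $\equiv$ for congruence modulo the right ideal generated by the elements $Y-\chi(Y)$ with $Y\in\mathrm{Lie}\,U_0$. The elements $E'=[X_\beta,E]$ and $E''=[X_\beta,E']$ lie in $\mathrm{Lie}\,U_0$. We have $\chi(E')=0$ and $[E',F]=\iota X_\beta$, where
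\[
(\iota,\chi(E''))=(4,-12\pi im)\ \text{ in Case I},\qquad (\iota,\chi(E''))=(1,-4\pi im)\ \text{ in Case II}.
\]
Put $\epsilon=\iota/(2\chi(E''))$ and $\widetilde F=F+\epsilon X_\beta^2$. Since $[E',X_\beta^2]\equiv-2\chi(E'')X_\beta$, we have $[E',\widetilde F]\equiv0$. For the other root vectors $Y$ of $U_0$, both $[Y,F]$ and $[Y,X_\beta^2]$ are $\equiv0$. Hence $\widetilde F$ preserves left $(U_0,\chi)$-equivariance.

Evaluation at $0$ spans the $(U_0,\chi^{-1})$-equivariant tempered functionals on $\mathcal S(X(\R))$. By the same calculation, its composite with $\omega(F-\epsilon X_\beta^2)$ is again equivariant. This composite vanishes, because the operator has weight $-2$ under $\delta^\vee$. Furthermore, for $x\in X$ the element $\mathrm{Ad}(x)F-F$ is a constant multiple of $tX_{-\alpha}$ in Case I, and is zero in Case II. So it contributes only a total derivative in $u$ to the integral. Integrating by parts twice in $t$, we obtain
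\begin{equation}\label{eq:left}
\langle W_w,F\xi\rangle=\langle W_w\cdot\widetilde F,\xi\rangle\qquad(w=w(b,d)).
\end{equation}

It remains to show that $T_w=W_w\cdot\widetilde F+(2\pi i)^{-1}\cL W_w$ vanishes. This function is quaternionic, of moderate growth, and $(U_0,\chi)$-equivariant. We have $[\widetilde F,E]\equiv-[E,F]+\iota/2$, and this element acts on the family $W_w$ as $-(\cE+\kappa)$. As $[\cL,b]=\cE+\kappa$, it follows that
\[
T_w\cdot(E-2\pi ib)=0.
\]
In Case I we also have $[[\widetilde F,X_\alpha],X_\alpha]=2\epsilon E^2$, which acts on $W_w$ as $-2\pi i\cdot2b^2/(3m)$. As $[[\cL,d],d]=2b^2/(3m)$, it follows that
\[
T_w\cdot(X_\alpha-2\pi id)^2=0.
\]
Thus $T_w\cdot(X_\alpha-2\pi id)$ is $(R,\psi_w)$-equivariant. By Fact 2.1\,(I) it equals $c_1(b,d)W_w$ for some function $c_1$.

Give $b$ and $d$ the degrees $2$ and $3$. Translation by $t(y)$ shows that $c_1$ is homogeneous of degree $-2+3=1$. Evaluation at $g=1$ shows that $c_1$ is smooth at the origin, because $w(0,0)\in\Omega$. Therefore $c_1=0$. Now in both cases $T_w=c_0(b,d)W_w$, where $c_0$ is smooth at the origin and homogeneous of degree $-2$. Hence $T_w=0$, and \eqref{eq:left} gives (I).

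For (II), let $x_1,x_2,x_3$ (Case I) or $x_1,x_2$ (Case II) be the roots of $f_w(x,1)$. They range over the Euclidean space $\sum x_i=0$, and $b=m|x|^2/2$, $d=mx_1x_2x_3$. We have $|\nabla b|^2=2mb$, $\nabla b\cdot\nabla d=3md$ and $|\nabla d|^2=2b^2/3$. It follows that $\cL$ is the Dunkl Laplacian on symmetric functions:
\begin{equation}\label{eq:dunkl}
\cL=\frac1{2m}\,\Pi^{-1}\,\mathrm{div}(\Pi\,\nabla),\qquad \Pi=\prod_{i<l}(x_i-x_l)^{2k}.
\end{equation}
By (I), the weight operator $-i(E-F)$ acts on $I_\xi$ as $\mathcal H=2\pi b-\cL/(2\pi)$. This operator is symmetric for the measure $\Pi\,dx$. For a polynomial $h$,
\begin{equation}\label{eq:herm}
\mathcal H\bigl(h\exp(-2\pi b)\bigr)=\bigl((\cE+\kappa)h-\cL h/(2\pi)\bigr)\exp(-2\pi b).
\end{equation}
So $\mathcal H$ is diagonalizable on $\mathcal P$, with finite-dimensional eigenspaces.

Let $\xi$ be a weight vector. Then $I_\xi$ is an eigenfunction of $\mathcal H$, and it is bounded together with its derivatives in $b$ and $d$. Subtract from it its orthogonal projection to the corresponding eigenspace of $\mathcal P$. The difference is a symmetric function orthogonal to $\mathcal P$, hence orthogonal to every polynomial in $x$ times $\exp(-\pi m|x|^2)$. It therefore vanishes, and $I_\xi\in\mathcal P$.

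The map $\xi(x)\mapsto(\mathrm{Ad}(x)^{-1}X_\alpha)\,\xi(x)$ preserves $\Xi$, and in Case I it multiplies $I_\xi$ by $2\pi id$. So the image of $\Xi$ is $\mathfrak a\exp(-2\pi b)$ for an ideal $\mathfrak a\subset\C[b,d]$. Stability under $[E,F]$ makes $\mathfrak a$ stable under $\cE$, and so $\mathfrak a$ is homogeneous. Finally, $W_{w(0,0)}$ is non-zero on $X(\R)$, and the $\SO(2)$-finite Schwartz functions are dense. Hence $I_\xi(0,0)\ne0$ for some $\xi$, and $\mathfrak a$ is the unit ideal.
\end{proof}

Let $C_j^{(k)}$ be the Gegenbauer polynomials, which are orthogonal for the weight $(1-x^2)^{k-1/2}$ on $[-1,1]$. Put
\[
d_b=\Bigl(\frac{4b^3}{27m}\Bigr)^{1/2},\qquad h_j=d_b^{\,j}\,C_j^{(k)}(d/d_b)\in\Q[b,d].
\]
In suitable polar coordinates, $d/d_b=\cos3\vartheta$ and $\Pi$ is proportional to $|x|^{6k}\sin^{2k}3\vartheta$. Thus \eqref{eq:dunkl} and Gegenbauer's differential equation give $\cL h_j=0$. By Proposition 3.1 and \eqref{eq:herm}, we may choose
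\begin{equation}\label{eq:xij}
\xi_j\in\Xi\ \text{ of weight }\kappa+3j\ \text{ with }\ I_{\xi_j}=h_j\exp(-2\pi b).
\end{equation}
The functions $I_{E^l\xi_j}$ with $l,j\ge0$ span $\mathcal P$. Moreover, if $\xi\in\Xi$ and $I_\xi=0$, then the same holds for each weight component of $\xi$. So $I_{s\xi}=0$ for all $s\in\widetilde S(\R)$, by \eqref{eq:borel}.

\section{Formal cusp forms and a converse theorem}

We now attach $q$-series to a system $a$, and show that their modularity is equivalent to the automorphy of \eqref{eq:rec}. For $g\in G(\A_f)$ and $\Phi\in\mathcal S(X(\A_f))$, put
\[
J_j(g,\Phi)=\sum_{b,d\in\Q}h_j(b,d)\Bigl(\int_{X(\A_f)}a_{w(b,d)}(xg)\,\Phi(x)\,dx\Bigr)q^b .
\]
Only pairs $(b,d)$ in a lattice, with $b>0$ and $|d|<d_b$, contribute. So every coefficient is a finite sum.

Let $\mathcal C_\kappa$ be the space of holomorphic cusp forms of weight $\kappa$ and arbitrary congruence level. The group $\widetilde S(\A_f)$ acts on it by right translation of the associated adelic forms.

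\begin{defn}
A \emph{formal cusp form} is a system such that, in both cases and for all $m$, $j$, $g$ and $\Phi$,
\begin{equation}\label{eq:formal}
J_j(g,\Phi)\in\mathcal C_{\kappa+3j},\qquad J_j(sg,\omega(s)\Phi)=s\cdot J_j(g,\Phi)\quad(s\in\widetilde S(\A_f)).
\end{equation}
\end{defn}

Suppose for the moment that $a$ is a system of polynomial growth, and put $\varphi_w(g)=a_w(g_f)W_w(g_\infty)$. Then the series \eqref{eq:rec} and its derivatives converge absolutely and have moderate growth. Indeed, we may take $\gamma\in S_\alpha(\Z)$. If its bottom row has length $r$, then $\gamma\in x_\alpha(\R)\alpha^\vee(1/r)K_\infty$. For $w$ in a lattice with $w_0\ne0$ we have
\[
\|w\cdot\alpha^\vee(1/r)\|\gg\max(r,\|w\|/r^2)\ge(r\|w\|)^{1/4},
\]
and \eqref{eq:decay} applies, with the loss of a power of $\|g_\infty\|$. In each case, and for $m$ of either sign, consider the subseries
\[
\varphi^{(m)}(g)=\sum_{x\in X(\Q)}\sum_{b,d}\varphi_{w(b,d)}(xg).
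\]
Explicitly,
\[
\varphi_{\rm I}^{(m)}(g)=\sum_{u\in\Q}\ \sum_{w_0=-m}\varphi_w(x_{-\alpha}(u)g),\qquad
\varphi_{\rm II}^{(m)}(g)=\sum_{w_0=0,\ w_1=-m}\varphi_w(g).
\]

\begin{lem}
Let $a$ have polynomial growth, and fix a case and $m>0$. Then \eqref{eq:formal} holds for all $j$, $g$ and $\Phi$ if and only if $\varphi^{(m)}$ is left invariant under $S(\Q)$.
\end{lem}

\begin{proof}
The function $\varphi^{(m)}$ is left $U(\Q)$-invariant and transforms by $\chi$ under $[U,U](\A)$. Given $g$, $\Phi$ and $\xi=v\otimes\Phi_\infty\in\Xi$, define a function on $\widetilde S(\A)$ by
\[
\Theta_\xi(s)=\int_{U(\Q)\backslash U(\A)}\varphi^{(m)}(nsgv)\,\theta_{\Phi_\infty\otimes\Phi}(ns)\,dn,
\]
and extend this linearly in $\xi$. Unfolding the sum over $X(\Q)$ gives
\[
\Theta_\xi(s)=\sum_{b,d}I_{s_\infty\xi}(b,d)\int_{X(\A_f)}a_{w(b,d)}(xs_fg)\,(\omega(s_f)\Phi)(x)\,dx.
\]
By \eqref{eq:borel} and \eqref{eq:xij}, the function $\Theta_{\xi_j}$ has weight $\kappa+3j$ and satisfies
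\[
\Theta_{\xi_j}(x_\delta(x)t(y)s_f)=y^{(\kappa+3j)/2}\,J_j(s_fg,\omega(s_f)\Phi)(x+iy).
\]
Hence \eqref{eq:formal} says exactly that all $\Theta_{\xi_j}$ are left $S(\Q)$-invariant. By the remarks following \eqref{eq:xij}, every $\Theta_\xi$ is a finite linear combination of right derivatives of the $\Theta_{\xi_j}$. So \eqref{eq:formal} is equivalent to the invariance of all $\Theta_\xi$.

The theta functions are left $S(\Q)$-invariant. For fixed $s$, they span a dense subspace of the part of $L^2(U(\Q)\backslash U(\A))$ on which $[U,U](\A)$ acts by $\chi^{-1}$. Therefore all $\Theta_\xi$ are invariant if and only if
\[
\varphi^{(m)}(\gamma nsgv)=\varphi^{(m)}(nsgv)
\]
for all $\gamma\in S(\Q)$, all $n,s,g$, and all $\SO(2)$-finite $v$. We have $G(\R)=U(\R)S(\R)Z_SK_\infty$, where $Z_S$ is a real torus centralizing $S$. Evaluation at a point of $Z_S$ is $\SO(2)$-finite. The lemma follows.
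\end{proof}

\begin{thm}
The map $\varphi\mapsto(a_w)$ identifies $\sS_k(N)$ with the space of formal cusp forms of weight $k$ and level $N$ which have polynomial growth.
\end{thm}

\begin{proof}
Let $a$ be a system of polynomial growth, and let $\varphi$ be the sum \eqref{eq:rec}. The second term of \eqref{eq:rec} is $S_\alpha(\Q)$-invariant, and the first is $\sum_{m\ne0}\varphi_{\rm II}^{(m)}$. The cosets in \eqref{eq:rec} are represented by the $x_{-\alpha}(u)$ and the Weyl element $n_\alpha$. So whenever the first term is $S_\alpha(\Q)$-invariant, we have
\begin{equation}\label{eq:rec2}
\varphi(g)=\sum_{m\ne0}\varphi_{\rm I}^{(m)}(g)+\sum_w\varphi_w(n_\alpha g).
\end{equation}

Suppose that $a$ comes from a cusp form. That form is $\varphi$, by Fact 2.1\,(II). In Case II, $\varphi^{(m)}$ is the $\chi$-Fourier coefficient of $\varphi$ along $[U,U]$. Since $S$ fixes this character, $\varphi^{(m)}$ is $S(\Q)$-invariant. Hence \eqref{eq:rec2} holds, and it shows that the same description is valid in Case I. By Lemma 4.2, $a$ is a formal cusp form.

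Conversely, let $a$ be a formal cusp form. By Lemma 4.2, each $\varphi^{(m)}$ with $m>0$ is $S(\Q)$-invariant. Translation by $\beta^\vee(-1)$, which sends $w$ to $-w$, gives the same for $m<0$. Hence $\varphi$ is $S_\alpha(\Q)$-invariant, and \eqref{eq:rec2} holds. The last sum in \eqref{eq:rec2} is invariant under $n_\alpha^{-1}S_\beta(\Q)n_\alpha=S_{\alpha+\beta}(\Q)$, and therefore so is $\varphi$. The groups $S_\alpha(\Q)$ and $S_{\alpha+\beta}(\Q)$ generate $G(\Q)$, so $\varphi$ is left $G(\Q)$-invariant.

Every term of \eqref{eq:rec} is quaternionic. By Fact 2.1\,(I), the center of the enveloping algebra acts on $W_w$ by a character, which is constant on the orbit $\{\Delta>0\}$. Thus $\varphi$ is an automorphic form. Integration over the center of $R$ kills the terms with $\gamma\notin B_\alpha(\Q)$, so the Fourier coefficients of $\varphi$ are the $\varphi_w$. The constant terms along the two maximal parabolic subgroups involve only those $w$ with $w_0=w_1=w_2=0$. They vanish, and so $\varphi\in\sS_k(N)$.
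\end{proof}

\begin{rem}
The terms of the Fourier expansion with non-trivial central character were also studied by Narita \cite{Na}. His abstract states that, for cusp forms, they receive no contribution from the discrete spectrum of the Jacobi group. For $G_2$ this appears to conflict with Case I, so we record a numerical check. The coefficients of the level one form of weight $6$ computed by Pollack \cite{P2}, summed over the cubics $x^3-bx+d$, give
\[
-7q+1710q^2+98820q^3+\cdots .
\]
These are the first terms of the weight $19$ form $\eta^{24}(-4E_6\theta+36E_4\,\partial\theta)$, where $\theta$ is the theta series of the lattice $A_2$ and $\partial$ is the Serre derivative.
\end{rem}

\section{Automatic convergence}

In this section we remove the growth condition from Theorem 4.3. Fix a formal cusp form $a$ of weight $k$ and level $N$. The letter $C$ denotes constants which may change from line to line. These, and the implied constants, depend only on $k$ and $N$. Put
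\[
B(Y)=\sup\bigl\{\,|a_w(g)|\,\Delta(w)^{-k-1}\ \bigm|\ g\in K_f,\ \Delta(w)>0,\ H(w)\le Y\,\bigr\}.
\]
Only $w\in N^{-1}\Z^4$ contribute, so $\Delta(w)\gg1$. If moreover $w_0\ne0$, then $\Delta(w)\ll H(w)^3$ by Lemma 2.2\,(I).

Let $m\in N^{-1}\Z$ be positive. For $x\in X(\A_f)$ and $g\in K_f$, put
\[
A_j(b;x,g)=\sum_dC_j^{(k)}(d/d_b)\,a_{w(b,d)}(xg).
\]
The following is a quantitative Sturm bound in the sense of \cite{P3}, made uniform in $j$.

\begin{lem}
With $T=C(j+\log(2+m))$, we have in both cases
\[
|A_j(b;x,g)|\ll(2+m+j)^C(1+b)^{\kappa/2}\max_{b'\le T,\ x',\ g'}|A_j(b';x',g')|.
\]
\end{lem}

\begin{proof}
The function $x\mapsto A_j(b;x,g)$ is invariant under $X(N\widehat\Z)$. Conjugating elements of $U_0(\A_f)\cap K(N)$ by $x$ and using \eqref{eq:sys}, we see that it vanishes unless the coordinates of $x$ lie in $(6mN)^{-1}\widehat\Z$. In particular, we may take $x$ to be rational. By \eqref{eq:iw} and \eqref{eq:sys},
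\begin{equation}\label{eq:red}
|a_{w(b,d)}(xg)|=s^{-k-1}|a_{w'}(g')|,\qquad w'=w(b,d)\cdot x_\beta(t)\alpha^\vee(s),\quad g'\in K_f,
\end{equation}
where $s\le6mN$ is the denominator of $u$ in Case I, and $s=1$ in Case II. We have $H(w')=3mb$ in Case I and $\Delta(w')=4m^3b$ in Case II. Hence the exponents $b$ which occur lie in a lattice of spacing $\gg(2+m)^{-3}$.

Put $\kappa'=\kappa+3j$ and $c(b)=\int_{K_f}\int_{X(\A_f)}|A_j(b;x,g)|^2\,dx\,dg$. By \eqref{eq:formal} and the unitarity of $\omega$, the function
\[
(\mathrm{Im}\,\tau)^{\kappa'}\int_{K_f}\int_{X(\A_f)}\Bigl|\sum_bb^{3j/2}A_j(b;x,g)\,q^b\Bigr|^2dx\,dg
\]
is invariant under $\SL_2(\Z)$. The strip $0\le\mathrm{Re}\,\tau\le1$, $\mathrm{Im}\,\tau\ge y_0$ meets each orbit in $O(1+1/y_0)$ points, and it meets every orbit when $y_0=\sqrt3/2$. We compare the hyperbolic integrals over the strips with $y_0=1/(4\pi b)$ and $y_0=\sqrt3/2$.

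Let $Q(y)=\Gamma(\kappa'-1,y)/\Gamma(\kappa'-1)$ be the normalized incomplete gamma function. Then $Q(1)\gg1$ and $Q(y)\le2^{\kappa'}\exp(-y/2)$. The comparison gives
\[
\frac{c(b)\,b^{1-\kappa}}{1+b}\le C\sum_{b'}c(b')\,b'^{\,1-\kappa}\,Q(10b').
\]
The right-hand side is finite, since the $J_j$ are cusp forms. Let $\Sigma$ be the supremum of the left-hand side over $b$. The terms with $b'>T$ contribute
\[
\ll\Sigma\,(2+m)^3\,2^{\kappa'}(1+T)\exp(-5T),
\]
which is at most $\Sigma/2$ if the constant in $T$ is large. Therefore $\Sigma\ll(2+m+j)^C\max_{b'\le T}c(b')$. Finally, the invariance and the support found above give
\[
|A_j(b;x,g)|^2\ll c(b)\ll(2+m)^2\max_{x',g'}|A_j(b;x',g')|^2 .\qedhere
\]
\end{proof}

We bound the maximum in Lemma 5.1 by \eqref{eq:red}. In Case I we have $w'_0\ne0$ and $H(w')\le3mT$. The number of $d$ which contribute is $\ll1+s^2d_{b'}$, and $|C_j^{(k)}|\ll(1+j)^{2k}$ on $[-1,1]$. Hence
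\begin{equation}\label{eq:b1}
|A_j(b;x,g)|\ll(2+m+j+b)^C\,B(3mT)\qquad\text{in Case I}.
\end{equation}
In Case II we have $\Delta(w')\le4m^3T$, and Lemma 2.2\,(II) applies to $w'$. Hence, for $g\in K_f$,
\begin{equation}\label{eq:b2}
|a_w(g)|\,\Delta(w)^{-k-1}\ll(2+m)^C\,B\bigl(2(m^3T)^{1/2}\bigr)\qquad\text{if }w_0=0,\ |w_1|=m.
\end{equation}
By Lemma 2.2\,(III), the maximum in Lemma 5.1 is finite. So the left-hand side of \eqref{eq:b2} is bounded for each $m$. The $w$ with $w_0\ne0$ and $H(w)\le Y$ have bounded discriminant. Together these show that $B(Y)<\infty$ for every $Y$.

\begin{thm}
Every formal cusp form has polynomial growth. Consequently, it is the system of Fourier coefficients of a unique element of $\sS_k(N)$.
\end{thm}

\begin{proof}
We claim that, for all sufficiently large $Y$,
\begin{equation}\label{eq:descent}
B(Y)\le Y^CB(Y^{4/5}).
\end{equation}
Iterating this shows that $B(Y)$ grows at most like $Y^{5C}$. By Lemma 2.2\,(II), the values $a_w(g)$ with $g\in K_f$ then grow at most like a power of $\Delta(w)$, and Theorem 4.3 applies. So it suffices to prove \eqref{eq:descent}.

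Let $H(w)\le Y$ and $g\in K_f$. We may assume that $w$ has minimal height in its orbit. If $w_0=0$, then $|w_1|\le Y^{1/2}$, and \eqref{eq:b2} gives the desired bound. Otherwise we may assume that $w_0=-m_0<0$, and $m_0\le Y^{1/2}$ by Lemma 2.2\,(II).

Put $L=Y^{3/4}/m_0\ge1$. Keep $w_0,w_1,w_2$ fixed, and consider the trigonometric polynomial
\[
P(\vartheta)=\sum_{w_3\in N^{-1}\Z}a_w(g)\,e(-\vartheta w_3).
\]
By Lemma 2.2\,(I), $w_3$ runs through an interval of length at most $L^2$. Each coefficient of $P$ is bounded by $\sup|P|$, which we now estimate.

By Dirichlet's theorem, $\vartheta=c/s+\eta$ with $c,s$ coprime, $1\le s\le L$ and $|\eta|\le1/(sL)$. We use Case I with $m=sm_0$. Write $w\cdot\alpha^\vee(1/s)=w(b,d)\cdot x_\beta(t)$. By \eqref{eq:iw} and \eqref{eq:sys},
\[
e(-cw_3/s)\,a_w(g)=a_w(x_\alpha(c/s)g)=s^{k+1}a_{w(b,d)}(xg'),
\]
where $x\in X(\Q)$, $g'\in K_f$ and $b=H(w)/(3m)$ do not depend on $w_3$. Moreover, $y=d/d_b$ is the affine coordinate which identifies the interval of $w_3$ with $(-1,1)$. So, up to a constant of modulus one,
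\[
e(-\eta w_3)=\exp(i\rho y),\qquad|\rho|\le\pi|\eta|L^2\le\pi L/s.
\]

Let $n=\lceil8|\rho|+C\log Y\rceil$. On $[-1,1]$, the first $n$ terms of the Taylor series of $\exp(i\rho y)$ approximate it within $|\rho|^n/n!\le2^{-n}$. Their sum is a polynomial bounded by $2$. The $L^2$-norms of the $C_j^{(k)}$ are bounded below, so this polynomial is a combination of the $C_j^{(k)}(y)$, $j<n$, with coefficients $O(1)$. The sum $P$ has $O(Y^{3/2})$ terms, each of size $O(Y^{3k+3}B(Y))$. If the constant in $n$ is large, we conclude that
\[
|P(\vartheta)|\ll s^{k+1}\sum_{j<n}|A_j(b;x,g')|+Y^{-1}B(Y).
\]
For $j<n$ we have
\[
mT\ll sm_0\,(L/s+\log Y)\ll Y^{3/4}\log Y.
\]
Thus \eqref{eq:b1} gives $|P(\vartheta)|\ll Y^CB(Y^{4/5})+Y^{-1}B(Y)$. Taking the supremum over $w$ and $g$, we find that $B(Y)\le Y^CB(Y^{4/5})+B(Y)/2$ for large $Y$. Since $B(Y)$ is finite, this proves \eqref{eq:descent}.
\end{proof}

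\section{Arithmeticity and $p$-adic weights}

We now transfer both parts of Fact 1.1 to $G_2$. For $\sigma\in\mathrm{Aut}(\C)$, let $c\in\widehat\Z^\times$ be such that $\sigma(\psi(x))=\psi(cx)$ on $\A_f$, and put $z_\sigma=\nu^\vee(c)$. This element is central in $M(\A_f)$ and acts on $R/[R,R]$ by $c$. Given a system $a$, put
\[
a_w^\sigma(g)=\sigma\bigl(a_w(z_\sigma^{-1}g)\bigr).
\]

\begin{thm}
Let $k\ge1$ and $N\ge1$.
\begin{enumerate}
\item[(I)] If $\varphi\in\sS_k(N)$ has coefficients $a_w$, then there is $\varphi^\sigma\in\sS_k(N)$ with coefficients $a_w^\sigma$. The map $\varphi\mapsto\varphi^\sigma$ is $\sigma$-linear and commutes with right translation by $G(\A_f)$.
\item[(II)] The space $\sS_k(N)$ has a basis whose coefficients $a_w(g)$ lie in $\Q(\mu_N)$ for $g\in K_f$, and in $\Q^{\rm ab}$ for all $g$.
\item[(III)] The eigenvalues of the double coset operators at primes $\ell\nmid N$ on a Hecke eigenform in $\sS_k(N)$ generate a number field. Every Galois conjugate of this system of eigenvalues occurs in $\sS_k(N)$.
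\end{enumerate}
\end{thm}

\begin{proof}
Write $z=z_\sigma$. The family $a^\sigma$ clearly satisfies \eqref{eq:sys}. By Theorem 5.2, assertion (I) follows once we verify \eqref{eq:formal} for it. Put $\Phi^\sigma(x)=\sigma(\Phi(z^{-1}xz))$. Since $h_j$ has rational coefficients, the series attached to $a^\sigma$ are given by
\[
J_j^\sigma(g,\Phi^\sigma)=\sigma\bigl(J_j(z^{-1}g,\Phi)\bigr).
\]

Consider Case I. For $s\in S(\A_f)$ put $s'=z^{-1}sz$. Conjugation by $z$ acts on $S$ as conjugation by $\mathrm{diag}(c,1)$. So Shimura's reciprocity law \cite[Chapter 6]{Sh} states that
\[
\sigma(s'\cdot f)=s\cdot\sigma(f)
\]
for forms $f$ of integral weight. By the definition of $\omega$ as an induced representation, $(\omega(z^{-1}nz)\Phi)^\sigma=\omega(n)\Phi^\sigma$ for $n\in U(\A_f)$. By Schur's lemma, $(\omega(s')\Phi)^\sigma$ and $\omega(s)\Phi^\sigma$ then differ by a smooth character of $\SL_2(\A_f)$, which is trivial. Therefore
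\[
s\cdot J_j^\sigma(g,\Phi^\sigma)=\sigma\bigl(J_j(z^{-1}sg,\omega(s')\Phi)\bigr)=J_j^\sigma(sg,\omega(s)\Phi^\sigma).
\]

In Case II, multiply $J_0$ by the unary theta series $\sum_{x\in\Q}\Phi'(x)q^{x^2}$, where $\Phi'\in\mathcal S(\A_f)$. The products have integral weight $k+1$. They are equivariant for the tensor product of two unary Weil representations, which is a representation of $\SL_2(\A_f)$. The preceding argument applies to them. The theta series have no common zero, even at the cusps, so we may divide by them again. This proves (I).

If $\sigma$ fixes $\mu_N$, then $z\in K(N)$, and so $a_w^\sigma(g)=\sigma(a_w(g))$ for $g\in K_f$. Thus the finite-dimensional space of the families $(a_w(g))_{w,\,g\in K_f}$ is stable under $\mathrm{Aut}(\C/\Q(\mu_N))$. Its reduced echelon basis is fixed by this group. Together with \eqref{eq:sys}, this gives (II). By (I), $\mathrm{Aut}(\C)$ permutes the finitely many systems of eigenvalues in $\sS_k(N)$, which gives (III).
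\end{proof}

For congruences we need the $q$-expansion principle for $p$-adic modular functions, in the following form (cf.\ \cite{Ka} and \cite[Chapter 3]{Hi}):
\begin{quote}
$(*)$ Let $f_1,\dots,f_n$ be elliptic modular forms of integral weights for $\Gamma(N')$, and let $\gamma\in\SL_2(\Z)$ be congruent to $1$ modulo the $p$-part $p^r$ of $N'$. If $\sum f_i$ has coefficients in $\cO$, then so does $\sum f_i|\gamma$.
\end{quote}
This is the irreducibility of the Igusa tower over a component of the modular curve, applied to the function $\sum f_i(p^r\tau)$.

\begin{thm}
Suppose that $p\nmid N$. For finitely many $k$, let $\varphi_k\in\sS_k(N)$ have coefficients $a_w^{(k)}$. If $\sum_ka_w^{(k)}(1)\in\cO$ for all $w$, then $\sum_ku^ka_w^{(k)}(1)\in\cO$ for all $w$ and all $u\in\Z_p^\times$.
\end{thm}

\begin{proof}
Put $a=\sum_ka^{(k)}$, and fix $v\in\Q^4$ with $\Delta(v)>0$. Translating $v$ by an element of $S_\beta(\Z)\cap K(N)$, we may assume that $v_0<0$ and $v_3\ne0$. Let $\ell\equiv1\pmod N$ be a prime, not dividing $6p$, at which $v_0$ and $v_3$ are units. Such primes are dense in $\Z_p^\times$. So it suffices to show that $\sum_k\ell^{-k-1}a_v^{(k)}(1)\in\cO$.

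We use Case I with $m=-\ell v_0$, and write
\[
w^*=v\cdot\alpha^\vee(1/\ell)=w(b_0,d_0)\cdot x_\beta(t_0).
\]
Choose a prime $\ell'\nmid p\ell$. Let $a'_w(g)$ be the average of $\psi(-w_3^*y)\,a_w(g\,x_\alpha(y))$ over $y\in\ell'^{-n}\Z_{\ell'}$. Then $a'$ comes from a sum of $G(\Z_\ell)$-invariant cusp forms. For $g\in G(\Q_\ell)$, the value $a'_w(g)$ equals $a_w(g)$ if $w_3\in w_3^*+\ell'^{\,n}\Z_{\ell'}$, and is zero otherwise. Take $n$ so large that $w^*$ is the only $w$ with its first three coordinates for which $a'_w$ can be non-zero on $x_{-\alpha}(\ell^{-1}\Z_\ell)$. This is possible by Lemma 2.2\,(I).

Let $\Phi^\ell$ be the characteristic function of a small neighborhood of $x_\beta(t_0)$ at the finite places other than $\ell$, normalized to have integral $1$. For $\Phi_\ell\in\mathcal S(X(\Q_\ell))$, let $J(\Phi_\ell)$ be the series $J_0(1,\Phi^\ell\otimes\Phi_\ell)$ attached to $a'$. It is a sum of cusp forms of the weights $3k+1$.

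Suppose that $\Phi_\ell$ is $\cO$-valued and supported on $u\in\Z_\ell$. Then $J(\Phi_\ell)$ involves only the values $a'_w(x_\beta(t))=a'_{w\cdot x_\beta(t)}(1)$ with $t\in\Q$. So it has coefficients in $\cO$. Apply $(*)$ and \eqref{eq:formal} to an element of $\SL_2(\Z)$ which is close to the Weyl element at $\ell$ and close to $1$ elsewhere. We find that $J(\widehat\Phi_\ell)$ has coefficients in $\cO$ as well. Here $\widehat\Phi_\ell$ is the unitary Fourier transform for the pairing $\psi_\ell(m(\pm uu'\pm3tt'))$.

Since $\ell$ divides $m$ exactly once, the characteristic function of $\ell^{-1}\Z_\ell\times(t_0+\Z_\ell)$ is such a transform. Subtracting the characteristic function of $\Z_\ell\times(t_0+\Z_\ell)$ and taking the coefficient of $q^{b_0}$, we obtain
\[
\sum_{u\in\ell^{-1}\Z_\ell^\times/\Z_\ell}a_{w^*}(x_{-\alpha}(u)_\ell)\in\cO.
\]
For such $u$ we have $x_{-\alpha}(u)\in x_\alpha(1/u)\,\alpha^\vee(\ell)\,G(\Z_\ell)$. Also $w_3^*=v_3/\ell^2$, so that $\sum_u\psi_\ell(w_3^*/u)=-1$. The sum is therefore $-a_{w^*}(\alpha^\vee(\ell)_\ell)$. As $\ell\equiv1\pmod N$, we may replace $\alpha^\vee(\ell)_\ell$ by the rational element $\alpha^\vee(\ell)$. By \eqref{eq:sys}, the sum equals $-\sum_k\ell^{-k-1}a_v^{(k)}(1)$, as required.
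\end{proof}

\begin{cor}
Suppose that $p\nmid N$. Let $\varphi\in\sS_k(N)$ and $\varphi'\in\sS_{k'}(N)$ have coefficients $a_w(1),a'_w(1)\in\cO$ with $a_w(1)\equiv a'_w(1)\pmod{p^n}$ for all $w$, where $n\ge1$. If some $a_w(1)$ is a unit, then $u^k\equiv u^{k'}\pmod{p^n}$ for all $u\in\Z_p^\times$. For odd $p$, this means that
\[
k\equiv k'\pmod{(p-1)p^{n-1}}.
\]
\end{cor}

\begin{proof}
Theorem 6.2, applied to $p^{-n}(\varphi-\varphi')$, gives $u^ka_w(1)\equiv u^{k'}a'_w(1)\pmod{p^n}$.
\end{proof}

Theorems 4.3, 5.2, 6.1 and 6.2 combine into the following counterpart of Fact 1.1.

\begin{thm}
For all $k\ge1$ and $N\ge1$, the Fourier expansion is an isomorphism from $\sS_k(N)$ onto the space of formal cusp forms of weight $k$ and level $N$. This space has a basis with cyclotomic coefficients, and each system of Hecke eigenvalues in it is defined over a number field. If $p\nmid N$ and the expansions $(a_w(1))_w$ of forms $\varphi_i\in\sS_{k_i}(N)$ converge $p$-adically, uniformly in $w$, to a non-zero bounded limit, then the characters $u\mapsto u^{k_i}$ of $\Z_p^\times$ converge to a character which depends only on that limit.
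\end{thm}

\end{document}
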